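\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amsthm,xspace,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\name}{\textsc{Muster}\xspace}
\newcommand{\E}{\mathbb{E}}
\newcommand{\reg}[1]{\mathsf{#1}}
\numberwithin{equation}{section}

\title{\name: Test-and-Set from Registers in Constant Expected Time Against an Oblivious Adversary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Test-and-set selects exactly one winner from a group of asynchronous processes. Since 2012, the fastest published implementation from read/write registers has taken $O(\log^* k)$ expected steps for $k$ participants under an oblivious adversary, and it has been open whether a constant number of steps suffices. We show that it does. We present a routine called \name that takes a fixed number of steps, never eliminates all of its participants, and with constant probability eliminates all but a constant number of them. It yields a linearizable test-and-set in which the largest number of steps taken by any process has constant expectation and an exponential tail. For $n$ processes, constant expectation can be achieved with $O(\log n)$ registers, so time and space are simultaneously optimal up to constant factors.
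\end{abstract}

\section{Introduction}

Test-and-set is among the simplest synchronization primitives, and it underlies many algorithms for mutual exclusion and renaming. Each process calls the object once, and exactly one caller wins. If processes communicate only by reading and writing registers, and none may wait for another, there is no deterministic solution even for two processes~\cite{Herlihy91}. Randomization removes this obstacle~\cite{TV02,AGTV92}, and the question becomes how many steps are needed.

The answer depends on what the scheduler knows. An \emph{oblivious} adversary interleaves the processes arbitrarily but does not see their coins. In this model, Alistarh and Aspnes obtained $O(\log\log n)$ expected steps for $n$ processes~\cite{AA11}, and Giakkoupis and Woelfel obtained $O(\log^* k)$ for $k$ participants~\cite{GW12,GW19}. Both algorithms repeat a short routine that discards most of the remaining contenders. In the faster one, each repetition takes $k$ contenders to $O(\log k)$. Whether constant expected time is possible is listed as an open problem in~\cite{GW19}.

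In this work, we answer the question positively with a routine, \name, that goes from any number of contenders to a constant number in a single application, with constant probability. The difficulty is that a process may give up only when it is \emph{certain} that someone else will remain, and a few reads reveal very little. \name therefore puts the discarded processes to work. They greatly outnumber the contenders, so if each of them performs a few randomly chosen operations, together they can run a long program on a contender's behalf. These programs run concurrently with no protection from one another. We show that harmful overlaps are rare, and we arrange that an overlap can only cost time.

Section~\ref{sec:model} fixes the model and recalls the standard building blocks. Section~\ref{sec:alg} describes \name. In Section~\ref{sec:main} we state its guarantee and derive constant-time test-and-set, and in Section~\ref{sec:space} we reduce the number of registers to $O(\log n)$. The Appendix contains the full analysis of \name.

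\section{Shared Memory and Sifters}\label{sec:model}

Finitely many processes with distinct identifiers share atomic multi-reader, multi-writer registers, all initially $0$. A \emph{step} is one read or one write. Local computation and private random choices are free. A \emph{schedule} is a sequence of process identifiers that says who takes the next step. It is \emph{oblivious} if it is fixed independently of the random choices. A schedule may stop giving steps to a process at any point. The \emph{max-step complexity} of an execution is the largest number of steps taken by any one process. Logarithms are to base $2$, and a \emph{geometric} variable equals $i\geq 1$ with probability $2^{-i}$.

\paragraph{Test-and-set.} The object stores a bit, initially $0$. Its operation sets the bit and returns the old value, and the caller that receives $0$ \emph{wins}. We require linearizability in every execution. Tromp and Vit\'anyi give a two-process implementation from $O(1)$ registers in which, against any adversary, each process finishes within $O(r)$ of its own steps with probability at least $1-2^{-r}$ (\cite{TV02}; see also \cite[Section 2.3]{GW19}). We call it a \emph{duel}.

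\paragraph{Splitters.} A splitter~\cite{Lamport87,MA95} uses two registers and at most four steps, and returns \emph{stop}, \emph{left} or \emph{right}. At most one caller stops, not all callers go left, and not all go right. In particular, a sole caller stops. To \emph{claim} an item, a process calls a splitter reserved for that item, and the claim succeeds if it stops.

\paragraph{Sifters.} In a sifter~\cite{AA11}, called a group election in~\cite{GW19}, each participant either \emph{survives} or \emph{loses}. In every execution in which all participants finish, at least one must survive.

Our starting point is the \emph{geometric sifter} of~\cite{GW12}. Each process draws a geometric level $\ell$, writes $F[\ell]\leftarrow 1$, and survives if it then reads $F[\ell+1]=0$. Let $X_\ell$ be the number of survivors of level $\ell$. All of them write before the first process of level $\ell+1$. Under an oblivious schedule, $X_\ell$ is thus dominated by the number of failures before the first success in independent trials of success probability $1/3$. Hence
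\begin{equation}\label{eq:geo}
\E[X_\ell]\leq 2, \qquad \E[X_\ell(X_\ell-1)]\leq 8\,.
\end{equation}
Each level has few survivors, but there can be about $\log k$ levels. To remove this factor we need a mechanism whose failure probabilities are \emph{summable} over the levels.

\section{The \name Algorithm}\label{sec:alg}

We first describe the three ideas in the algorithm informally.

\paragraph{Teams.} The survivors of the geometric sifter become \emph{captains}. A captain of level $\ell$ is hidden among roughly $2^\ell$ processes, so the adversary can rarely run it without running many others. Some captains acquire a number $v$, much smaller than $\ell$, and recruit a \emph{team} from these other processes. Each member performs at most one action, drawn at random. The probabilities are so widely separated that the first occurrences of the actions follow a prescribed order. They are also all multiplied by a secret random factor, so the adversary does not know when these first occurrences happen. As a result, a team behaves almost like a single process that atomically inspects the teams that came before it and then records its own arrival.

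\paragraph{Deferring safely.} A team that arrived after a team with a larger number defers upward. Any other team, except the very first, defers downward to a smaller team that does not defer upward. A write-then-read handshake makes it impossible for all teams to defer, whatever the coins do. Within a team, a member resigns and may leave once a teammate is seen to be still active. Only the last members to resign act for the team, and by then its observations have all been reported. With constant probability, exactly one member of the first team never resigns, which lets all of its teammates leave.

\paragraph{Clocks.} All of this requires other processes to do work while a given process waits for a constant number of its own steps. The adversary can prevent that by running the waits one after another. Such a schedule, however, contains a long chain of disjoint intervals. We use the chain to advance a counter to a secret threshold, at which point one process is forced to survive and the others are released.

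\subsection{Parameters and random choices}

Let $\ell_0$ be a large absolute constant. For $\ell\geq\ell_0$ and $v\geq 1$, put
\[
N_\ell=\lceil 2^{\ell/100}\rceil,\qquad \rho_\ell=N_\ell^2\,2^{-\ell},\qquad V_\ell=(2\log\ell+1)^3,\qquad \lambda_v=1000\,v^4 .
\]
For each $\ell\geq \ell_0$ there is a set $\mathcal{C}_\ell$ of $\ell^2$ \emph{captain names} and a set $\mathcal{R}_\ell$ of $N_\ell^5$ \emph{recruit names}. These sets are disjoint, and $W(a)$ denotes the size of the set containing the name $a$. Let
\[
\eta=\sum_{\ell\geq\ell_0}\left(\ell^{-2}+N_\ell^{-5}\right)=\sum_a W(a)^{-2}.
\]
We take $\ell_0$ large enough that $\eta\leq 1$, that $\sum_{\ell\geq\ell_0}\rho_\ell\leq 1$, and that for all $\ell\geq\ell_0$,
\begin{equation}\label{eq:params}
V_\ell\leq\ell\leq N_\ell,\qquad \lambda_v^{10\lambda_v}\leq \frac{N_\ell}{4\ell}\quad\mbox{for all } v\leq V_\ell\,.
\end{equation}
This is possible because $\lambda_v\log\lambda_v$ is polylogarithmic in $\ell$ when $v\leq V_\ell$.

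A process has a captain role and a recruit role, and it may play both, one or neither. It makes the following choices, independently for the two roles.
\begin{itemize}
\item \emph{Captain coins:} a geometric level $\ell$, a uniform name in $\mathcal{C}_\ell$ if $\ell\geq\ell_0$, an independent geometric $j$, and a uniform integer $v\in[j^3,(j+1)^3)$.
\item \emph{Recruit coins:} a level $m\geq\ell_0$, chosen with probability $\rho_m$ (with the remaining probability there is none), a uniform name $b\in\mathcal{R}_m$, a uniform target $w\in\{1,\ldots,m\}$, and a uniform $h\in\{1,2\}$.
\end{itemize}

\subsection{The program}

Every process runs the following lines. A role that \emph{drops out} does nothing more before line~15, although its process still performs the waits. The words \emph{exempt}, \emph{stay} and \emph{pinned} refer to local flags of the process.

\begin{enumerate}
\item[1.] Write $F[\ell]\leftarrow 1$.
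\item[2.] If $m$ was drawn, read $F[m+1]$. If it is $0$, become a \emph{recruit}.
\item[3.] Read $F[\ell+1]$. If it is $0$, become a \emph{captain} if $\ell\geq\ell_0$, and become exempt otherwise.
\item[4.] (Captain, recruit.) Claim the role's name $a$. On success, the process \emph{holds} $a$: it draws a uniform \emph{threshold} $\theta_a\in\{1,\ldots,W(a)^2\}$ and writes $\reg{Tick}[a,0]\leftarrow\theta_a$. A captain whose claim fails becomes exempt.
\item[5.] Read $\reg{Door}$.
\item[6.] Every captain writes $\reg{Door}\leftarrow 1$. Then each role drops out unless its claim succeeded and line~5 returned $0$.
\item[7.] (Captain.) Write $G[j]\leftarrow 1$, read $G[j+1]$, and drop out if it is $1$. If $j>2\log\ell$, become exempt and drop out. Claim the team number $v$, and on failure become exempt and drop out. Otherwise draw a uniform \emph{seed} $s\in\{0,\ldots,\lambda_v-1\}$ and \emph{post} team $v$ by writing $\reg{Post}[v]\leftarrow(\ell,s)$.
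\item[8.] Perform \textbf{Wait 1}, during which a recruit may become a \emph{member} of team $w$.
\item[9.] (Captain.) Read $\reg{Fin}[v]$. If it is $0$, stay.
\item[10.] (Member.) \emph{Resign} by writing $\reg{State}[b]\leftarrow(w,\mathrm{resigned})$. Then read $\reg{Fin}[w]$, and drop out if it is $0$.
\item[11.] Perform \textbf{Wait 2}.
\item[12.] (Member.) Read $\reg{OK}[b]$, and drop out if it is $1$. Otherwise become a \emph{delegate} and write $\reg{Query}[w]\leftarrow 1$.
\item[13.] Perform \textbf{Wait 3}.
\item[14.] (Delegate.) Read $\reg{Zero}[w,\reg{Big}[w]]$ and $\reg{Big}[w]$. If they are $0$ and $1$ respectively, take branch~(U). Otherwise take branch~(D).
\begin{itemize}
\item[(U)] Write $\reg{Up}[w]\leftarrow 1$. Read $\reg{Mark}[w]$, and stay if it is $1$.
\item[(D)] Read $i\leftarrow\reg{Hint}[w]$. If $i=0$, or if a read of $\reg{Arr}[i]$ returns $0$, stay. Otherwise write $\reg{Mark}[i]\leftarrow 1$, read $\reg{Up}[i]$, and stay if it is $1$.
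\end{itemize}
\item[15.] For each name $a$ held, write $\reg{Retired}[a]\leftarrow 1$ and then read $\reg{Tick}[a,\theta_a]$. If it is nonzero, the name and the process are pinned.
\item[16.] Read $\reg{Done}$. Survive if exempt, or if pinned, or if the stay flag is set and $\reg{Done}=0$. Otherwise lose.
\end{enumerate}

Here $\reg{Zero}[w,X]$ is a bit indexed by a team $w$ and by the address of a register $X$.

\subsection{The waits}

Each wait consists of two consecutive \emph{halves}. Each half consists of a \emph{clock round} followed by a \emph{service round}. The service round is a join in Wait~1, a witness search in Wait~2, and a lookup in Wait~3. The random \emph{picks} below are independent. Their probabilities sum to at most $1$, and with the remaining probability the round does nothing.

\paragraph{Clock round.} Pick a name $a$ and an index $1\leq r\leq W(a)^2+1$, each pair having probability $W(a)^{-5}$. Read $\theta\leftarrow\reg{Tick}[a,r-1]$, then $\reg{Retired}[a]$, then $\reg{Done}$. If $\theta\neq 0$ and the other two values are $0$, write $\reg{Tick}[a,r]\leftarrow\theta$ when $r\leq\theta$, and write $\reg{Done}\leftarrow 1$ when $r=\theta+1$.

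\paragraph{Join.} Only a recruit that has not dropped out does anything, and only in half $h$. It reads $\reg{Post}[w]$ and drops out unless the value is $(m,s)$ for some $s$. Otherwise it becomes a member of team $w$ and writes $\reg{State}[b]\leftarrow(w,\mathrm{active})$. In its next step, the \emph{action step}, it performs at most one of the following $3w+2$ \emph{actions}. Each single action of tier $d$ has probability $\lambda_w^{-(10s+2d-1)}$.
\begin{center}
\begin{tabular}{|c|l|}
\hline
tier & actions of team $w$\\
\hline
1 & read $\reg{Arr}[i]$, for $1\leq i<w$; \quad read $\reg{Big}[i]$, for $1\leq i<w$\\
2 & read $\reg{Big}[w]$\\
3 & write $\reg{Arr}[w]\leftarrow 1$\\
4 & write $\reg{Big}[i]\leftarrow 1$, for $1\leq i<w$; \quad read $\reg{Gate}$; \quad write $\reg{Gate}\leftarrow 1$\\
5 & write $\reg{Fin}[w]\leftarrow 1$\\
\hline
\end{tabular}
\end{center}
A member that reads $0$ from a register $X$ in tier 1 or 2 \emph{reports} it by writing $\reg{Zero}[w,X]\leftarrow 1$. A member that reads $0$ from $\reg{Gate}$ is a \emph{gatekeeper}. It sets its stay flag and drops out, so it never resigns. Informally, $\reg{Arr}[i]$ says that team $i$ has arrived, and $\reg{Big}[i]$ says that a larger team has arrived.

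\paragraph{Witness search.} Pick an ordered pair $(c,c')$ of names from the same set $\mathcal{R}_\ell$, each pair having probability $W(c)^{-3}$. Read $\reg{State}[c]$ and then $\reg{State}[c']$. If they are $(u,\mathrm{resigned})$ and $(u,\mathrm{active})$ for the same $u$, write $\reg{OK}[c]\leftarrow 1$.

\paragraph{Lookup.} Pick integers $1\leq i<u$, each pair having probability $u^{-3}$. Read $\reg{Query}[u]$, then $\reg{Zero}[u,\reg{Arr}[i]]$, then $\reg{Zero}[u,\reg{Big}[i]]$. If the values are $1,0,1$, write $\reg{Hint}[u]\leftarrow i$.

\medskip

Finally, we pad the program. Every operation above has its own slot, and a process that skips the operation performs a dummy read in that slot. The action step is a \emph{single} slot, whichever action is drawn. All processes thus take the same constant number of steps, and an oblivious schedule fixes the time of every slot in advance.

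\section{Constant Time for Test-and-Set}\label{sec:main}

The guarantee for \name is as follows.

\begin{proposition}\label{prop:main}
For a sufficiently large absolute constant $\ell_0$, and $C=300\ell_0+3$, \name takes $O(1)$ steps per process and has these two properties.
\begin{enumerate}
\item[(i)] In every execution in which all participants finish, at least one survives.
\item[(ii)] For any number of participants and any oblivious schedule, with probability at least $1/5$ there are at most $C$ survivors.
\end{enumerate}
\end{proposition}

The proof is in the Appendix. Part~(i) uses only the order of reads and writes. For part~(ii), we show that nearly every process is either helped during its wait or sees a clock run out. We then show that the teams obtain consistent pictures of their order of arrival, so that no delegate has to stay. The proposition gives our main result.

\begin{theorem}\label{thm:time}
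There is a randomized linearizable test-and-set from read/write registers whose max-step complexity $S$ satisfies
\[
\E[S]=O(1)\qquad\mbox{and}\qquad \Pr[S>t]\leq 2^{1-ct}\quad\mbox{for all } t\geq 0
\]
under every oblivious schedule, where $c>0$ is an absolute constant. The algorithm needs no bound on the number of processes.
\end{theorem}

\begin{proof}
We use the construction of Giakkoupis and Woelfel~\cite[Figure 3]{GW19}. A process first reads an entry bit, loses if it is set, and otherwise sets it. It then goes through stages $1,2,\ldots$, each with its own sifter, splitter and duel. In stage $i$ it calls the sifter and, if it survives, the splitter. It loses if it goes left, and it enters stage $i+1$ if it goes right. If it stops, it plays duels $i,i-1,\ldots,1$ until it loses one, and it wins if it wins them all. By \cite[Theorem 1]{GW19}, this is a linearizable test-and-set for any choice of sifters. We use an independent copy of \name in each stage, and we pad the splitters to four steps.

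Fix the coins of the sifters before stage $i$. This determines who enters stage $i$ and when they take their steps there, so the $i$th sifter faces an oblivious schedule. It therefore leaves at most $C$ survivors with conditional probability at least $1/5$. Once this happens, fewer than $C$ further stages are entered, because each splitter removes at least one process. The number $R$ of stages entered thus satisfies
\begin{equation}\label{eq:stages}
\Pr[R\geq C+r]\leq (4/5)^r .
\end{equation}

Let $Z_i$ be the largest number of steps a process takes in duel $i$. Then $S\leq O(1+R)+\sum_{i\leq R}Z_i$. The variable $R$ depends only on the sifter coins, and $Z_i$ depends only on these and on the coins of duels $i,i+1,\ldots$ Expose the sifter coins, and then the coins of duels $R,R-1,\ldots,1$ in turn. Each $Z_i$ is conditionally dominated by a constant multiple of a geometric variable. Hence $\E[e^{\delta S}\mid R]\leq e^{O(\delta)(1+R)}$ for small $\delta>0$. By \eqref{eq:stages}, $\E[e^{\delta S}]\leq 2$ for a small enough absolute constant $\delta$, and both claims follow.
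\end{proof}

The tail is optimal up to the value of $c$. Even for two processes, every implementation has an oblivious schedule under which some process needs at least $t$ steps with probability at least $4^{-t}$~\cite{GW19}. Note also that only the time bound depends on obliviousness. Against any adversary, $k$ participants use at most $k$ stages, so the algorithm remains correct and terminates with probability one.

\section{Optimal Space}\label{sec:space}

As described, \name addresses infinitely many registers. For $n$ processes, $\Omega(\log n)$ registers are necessary~\cite{SP89,GW12}. We can match this bound while keeping constant expected time.

\begin{theorem}\label{thm:space}
For $n\geq 2$ processes, there is a randomized linearizable test-and-set from $O(\log n)$ registers of $O(\log n)$ bits whose expected max-step complexity is $O(1)$ under every oblivious schedule.
\end{theorem}

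\begin{proof}
We first truncate \name to a \emph{capacity} $k$. Let $\ell_1=\ell_0+\lceil 2\log k\rceil$. A process that draws $\ell$, $j$ or $m$ larger than $\ell_1$ takes only dummy steps and survives. A round is skipped if it picks a name of level above $\ell_1$ or a team number above $\ell_1$. If no process draws such a large value, the skipped rounds would have written nothing, and all outputs are those of \name. So the truncated routine is a sifter for any number of participants.

With at most $k$ participants, a large value is drawn with probability at most
\[
k\Big(2^{1-\ell_1}+\sum_{m>\ell_1}\rho_m\Big)\leq k\,2^{-\ell_1/2}\leq 2^{-\ell_0/2}\leq \frac1{30}\,,
\]
since $\ell_0$ is large. Proposition~\ref{prop:main}(ii) then holds with $1/6$ in place of $1/5$. A name $a$ uses $O(W(a)^2)$ registers, and there are $O(\ell_1^2)$ other registers. The total is $O(2^{0.15\ell_1})=O(k^{0.3})$.

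Now let $H=\lceil\log n\rceil$. After the entry bit, run the geometric sifter once with its levels capped at $H$. This takes $O(H)$ registers. Each level below $H$ has at most $2$ expected survivors, as in \eqref{eq:geo}, and level $H$ has at most $n2^{1-H}\leq 2$. So more than $H^2$ processes survive with probability at most $2/H$.

The survivors run $M=\lceil H^{0.4}\rceil$ stages as in Theorem~\ref{thm:time}, with sifters of capacity $H^2$. These stages use $O(MH^{0.6})=O(H)$ registers. A process that goes right in stage $M$ calls the test-and-set of Giakkoupis, Helmi, Higham and Woelfel~\cite[Theorem 3]{GHHW}. That object uses $O(\log n)$ registers of $O(\log n)$ bits and has expected max-step complexity $O(\log^* n)$ under oblivious schedules. Its losers lose, and its winner plays duels $M,\ldots,1$. It thus takes the place of all stages after $M$, and correctness is unchanged.

Given the sifter coins, this last object faces an oblivious schedule. Arguing as for \eqref{eq:stages}, the expected max-step complexity is at most
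\[
O(1)+\left(\frac{2}{H}+(5/6)^{M-C}\right)O(M+\log^* n)=O(1).
\]
Every stored value has $O(\log n)$ bits.
\end{proof}

\section{Related Work}

Randomized test-and-set from registers goes back to the two-process algorithm of Tromp and Vit\'anyi~\cite{TV02} and the $O(\log n)$ tournament of Afek et al.~\cite{AGTV92}. Alistarh et al.\ made the bound $O(\log k)$~\cite{AAGGG10}. These results hold against a strong adversary, which sees all coins flipped so far.

Sifting was introduced by Alistarh and Aspnes~\cite{AA11}. Their processes choose at random whether to read or to write a register, and our use of $\reg{Gate}$ is a version of that idea. Aspnes applied sifting to consensus, letting many processes act on random bits drawn by one of them~\cite{Aspnes12}. Our seeds are shared in a similar way.

The closest work is that of Giakkoupis and Woelfel~\cite{GW12,GW19}. We use both their geometric sifter and their reduction from test-and-set to sifting. Their $O(\log^* k)$ bound also holds against a location-oblivious adversary, which is somewhat stronger than ours. Giakkoupis et al.\ achieved $O(\log^* n)$ time with $\Theta(\log n)$ registers by placing a space-efficient backup behind that algorithm~\cite{GHHW}, and Section~\ref{sec:space} follows the same plan. Theorems~\ref{thm:time} and~\ref{thm:space} improve both time bounds to $O(1)$ for the oblivious adversary.

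Constant bounds are known for other cost measures. Golab, Hendler and Woelfel elect a leader with $O(1)$ remote memory references~\cite{GHW06}. They also organize processes into teams that share work, but their processes may wait indefinitely for one another. Recently, Alistarh and Ellen gave a deterministic obstruction-free algorithm in which a process running alone finishes in $O(1)$ steps~\cite{AE26}. Under contention, that algorithm need not terminate. Finally, the write-then-read handshake is classical in mutual exclusion (see, for example,~\cite{Lamport87}), and helping is a standard device in wait-free computing~\cite{Herlihy91}.

\section{Conclusions}

Against an oblivious adversary, test-and-set from registers takes constant expected time, and this is compatible with optimal space. Our constants are enormous, mainly because of \eqref{eq:params}. The result settles the asymptotic question and does not give a practical algorithm. It would be interesting to find a constant-time sifter with small constants.

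The analysis relies on the adversary never learning the levels, seeds and thresholds. It therefore says nothing about the running time against adversaries that observe past coin flips, and in particular it leaves the strong adversary untouched.

\appendix

\section{Analysis of \name}

\subsection{Someone survives}

We begin with Proposition~\ref{prop:main}(i). Suppose that all participants finish and lose. Then nobody is exempt or pinned.

A clock round that writes $\reg{Done}$ has read $\reg{Tick}[a,\theta_a]\neq 0$ and then $\reg{Retired}[a]=0$ for some name $a$. The holder of $a$ would then be pinned in line~15. So $\reg{Done}$ is never written, and it follows that nobody sets the stay flag.

A process of maximum level reads $0$ in line~3. It is not exempt, so it is a captain. No captain's claim fails, and the first captain to write $\reg{Door}$ has read $0$ there. Hence some captain reaches line~7. Among those that do, one with maximum $j$ reads $G[j+1]=0$ and posts a team.

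Next, every posted team $v$ has a delegate. Its captain does not stay, so some member writes $\reg{Fin}[v]$. There are no gatekeepers, so all members resign. Let $b$ be the name of the last one to do so. This member reads $\reg{Fin}[v]=1$. The bit $\reg{OK}[b]$ is never set, since that requires a teammate to be active after $b$ has resigned. So this member becomes a delegate.

Call a posted team \emph{anchored} if none of its delegates takes branch~(U). The largest posted team $v$ is anchored, because only larger teams write $\reg{Big}[v]$. Now let $v$ be any anchored team. One of its delegates takes branch~(D) and does not stay. It therefore finds an $i<v$ with $\reg{Arr}[i]=1$, so that team $i$ is posted, and it writes $\reg{Mark}[i]$ before reading $\reg{Up}[i]=0$. A delegate of team $i$ taking branch~(U) would write $\reg{Up}[i]$ later than this, read $\reg{Mark}[i]=1$, and stay. Hence team $i$ is anchored as well. There is then no smallest anchored team, which is a contradiction.

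\subsection{Waits and clocks}

We turn to part~(ii) and fix an oblivious schedule. We may assume that all participants finish, because appending the missing steps can only add survivors. Throughout, $o(1)$ denotes a quantity that tends to $0$ as $\ell_0\to\infty$, uniformly over schedules and numbers of participants.

Let $t_0$ be the time of the first write to $\reg{Door}$, and let $T$ be the time of the first write to $\reg{Done}$. The time of an event that never occurs is $\infty$. The program has the following dependence structure.
\begin{itemize}
\item The levels $\ell$ alone determine who is a captain, and hence determine $t_0$.
\item The captain coins determine who is exempt and who posts which team.
\item The captain and recruit coins determine who holds each name, who belongs to each team, and the times of the members' action steps.
\end{itemize}
None of these depend on the seeds, actions, thresholds or picks.

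Our first lemma concerns only the schedule. Fix one of the three waits, and view each process's execution of it as an interval of time. We say that $q$ \emph{serves} $p$ if a half of $q$'s wait lies inside $p$'s wait, where $q=p$ is allowed. Given a set $Q$ of processes, a time $t$, and positive integers $P$ and $L$, call $p\in Q$ \emph{$(Q,t,P,L)$-neglected} if
\begin{itemize}
\item its wait starts after $t$,
\item fewer than $P$ processes of $Q$ serve it, and
\item there do not exist $L$ pairwise disjoint clock rounds between $t$ and the end of its wait.
\end{itemize}

\begin{lemma}\label{lem:neglect}
Fewer than $2PL$ processes are $(Q,t,P,L)$-neglected.
\end{lemma}

\begin{proof}
Consider the neglected processes whose waits contain a given time $x$. Each has a half that ends by $x$ or a half that starts after $x$. Among those of the first kind, the one whose wait starts earliest is served by all of them, so there are fewer than $P$. Among those of the second kind, the same holds for the one whose wait ends latest. Thus fewer than $2P$ of the waits contain $x$.

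Greedy coloring in order of starting time now splits the neglected waits into at most $2P$ families of pairwise disjoint intervals. If there were $2PL$ such waits, one family would have $L$ of them. Each starts after $t$ and contains a clock round, so the last of them would not be neglected.
\end{proof}

\begin{lemma}\label{lem:clock}
With probability at least $1-4\eta$, both of the following hold.
\begin{enumerate}
\item[(a)] At most one name is pinned.
\item[(b)] Let $a$ be a held name, and let $t$ be no later than the end of its holder's Wait~3. If $W(a)^9$ pairwise disjoint clock rounds lie between the write to $\reg{Tick}[a,0]$ and $t$, then $T\leq t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix the captain and recruit coins. For a held name $a$, let $\tau_a(0)$ be the time of the write to $\reg{Tick}[a,0]$. For $r\geq1$, let $\tau_a(r)$ be the earliest end of a clock round that picks $(a,r)$, starts after $\tau_a(r-1)$, and reads $\reg{Retired}[a]$ before it is written. These times are nondecreasing in $r$. They depend on the picks but not on the thresholds. By induction, as long as $\reg{Done}=0$, each register $\reg{Tick}[a,r]$ with $r\leq\theta_a$ is first written exactly at time $\tau_a(r)$. Consequently
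\[
T=\min_a\ \tau_a(\theta_a+1).
\]

For (a), fix the picks, and let $T_{-a}$ be the same minimum taken over the names other than $a$. We have $T=T_{-a}$ for all names but at most one. If $a$ is pinned, some round read $\reg{Tick}[a,\theta_a-1]\neq0$ and then $\reg{Done}=0$, so $\tau_a(\theta_a-1)<T$. A pinned name with $T=T_{-a}$ therefore satisfies
\[
\tau_a(\theta_a-1)<T_{-a}\leq\tau_a(\theta_a+1).
\]
Given the other thresholds, at most two values of $\theta_a$ satisfy these inequalities. So (a) fails with probability at most $\sum_a 2W(a)^{-2}=2\eta$.

For (b), write $W=W(a)$. It suffices to treat the earliest $t$ satisfying the hypothesis, with one fixed chain of $W^9$ disjoint rounds. Neither depends on the picks. If the picks along the chain contain $(a,1),(a,2),\ldots,(a,W^2+1)$ as a subsequence, then $T\leq\tau_a(W^2+1)\leq t$. The expected number of independent picks needed to see this subsequence is $(W^2+1)W^5\leq 2W^7$. By Markov's inequality, the chain fails with probability at most $2W^{-2}$. Summing over the names gives $2\eta$.
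\end{proof}

\subsection{Ordering the teams}

A \emph{key step} of a team is the first performance of one of its actions by one of its members. A team \emph{completes} when it first writes its register $\reg{Fin}$.

\begin{lemma}\label{lem:order}
With probability at least $39/40$, every team $v$ has the following properties.
\begin{enumerate}
\item[(a)] It performs no action before it has performed all of its actions of lower tiers. Once $\lambda_v^{10\lambda_v}$ of its members have taken their action steps, it has performed all of its actions.
\item[(b)] At each key step of a team $u<v$, and at the first time that a team other than $v$ completes, team $v$ has performed either none or all of its actions.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix the captain and recruit coins. The seeds and actions are then independent across teams. List the members of team $v$ in the order of their action steps, and extend the list with infinitely many fictitious members that draw actions but never move. Write $\lambda=\lambda_v$, and let $s$ be the seed.

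For a given action of tier $d$, the position of the first member to draw it lies in
\[
\big(\lambda^{10s+2d-2},\ \lambda^{10s+2d}\big]
\]
except with probability at most $1/\lambda+e^{-\lambda}\leq 2/\lambda$. There are at most $5v$ actions, so this holds for all of them except with probability at most $10v/\lambda$. In that case (a) holds.

Let $n(t)$ be the number of members that have taken their action steps by time $t$. In the same case, the team has performed none or all of its actions at time $t$ unless
\begin{equation}\label{eq:busy}
\lambda^{10s}<n(t)<\lambda^{10s+10}.
\end{equation}
For fixed $t$, at most one of the $\lambda$ seeds satisfies \eqref{eq:busy}. The times listed in (b) are determined by the other teams, and there are at most $1+\sum_{u<v}(3u+2)\leq 3v^2$ of them. The total failure probability is thus at most
\[
\sum_{v\geq1}\frac{10v+3v^2}{1000\,v^4}\leq\frac{13}{1000}\cdot\frac{\pi^2}{6}<\frac1{40}\,. \qedhere
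\]
\end{proof}

Property (b) is deliberately one-sided. A large team may run entirely between two key steps of a smaller team, and we must allow for this.

Call team $v$ \emph{leading} if its first read of $\reg{Big}[v]$ returns $0$. If team $v$ completes, call $i<v$ a \emph{predecessor} of $v$ if the first reads of $\reg{Arr}[i]$ and $\reg{Big}[i]$ by team $v$ return $1$ and $0$ respectively. The \emph{first team} is the one that completes earliest, if any does.

\begin{lemma}\label{lem:structure}
Suppose that the conclusions of Lemma~\ref{lem:order} hold.
\begin{enumerate}
\item[(a)] When the first team completes, no other team has performed any action.
\item[(b)] Every predecessor is a leading team.
\item[(c)] Every leading team that completes, other than the first team, has a predecessor.
\end{enumerate}
\end{lemma}

\begin{proof}
When the first team completes, no other team has performed all of its actions. Lemma~\ref{lem:order}(b) then gives (a).

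For (b), let $i$ be a predecessor of $v$. The first write to $\reg{Arr}[i]$ is a key step of team $i$, and it precedes the first read of $\reg{Arr}[i]$ by team $v$. By Lemma~\ref{lem:order}(b), it precedes every action of team $v$. Team $i$ first reads $\reg{Big}[i]$ earlier still. Team $v$ later finds $0$ in this register, which is never reset, so team $i$ found $0$ too.

For (c), let $t$ be the time at which team $v$ first reads $\reg{Big}[v]$. No larger team has acted by time $t$. Otherwise, by Lemma~\ref{lem:order}(b), it would have performed all of its actions, including a write to $\reg{Big}[v]$. By (a), the first team has written its register $\reg{Arr}$ before $t$. Let $i$ be the largest index such that $\reg{Arr}[i]$ is written before $t$. Team $v$ writes $\reg{Arr}[v]$ only after $t$, so $i<v$.

At the first write to $\reg{Arr}[i]$, team $v$ has not performed all of its actions, so it has performed none. Its first read of $\reg{Arr}[i]$ therefore returns $1$. The register $\reg{Big}[i]$ is written only by teams $u>i$, and only after $\reg{Arr}[u]$ has been written. By the maximality of $i$, it is still $0$ at time $t$. Team $v$ first reads it before $t$, so $i$ is a predecessor.
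\end{proof}

\subsection{Captains and members receive help}

\begin{lemma}\label{lem:exempt}
With probability at least $99/100-o(1)$, at most $300\ell_0$ processes are exempt and every recruit's claim succeeds.
\end{lemma}

\begin{proof}
A claim can fail only if another process claims the same item. We apply \eqref{eq:geo} to the array $F$, and also to the array $G$, whose users are determined independently of the values $j$. The expected number of exempt processes is at most
\[
2\ell_0+\sum_{\ell\geq\ell_0}\frac{8}{\ell^2}+\sum_{\ell\geq\ell_0}2\cdot\frac{2}{\ell^2}+\sum_{j\geq1}\frac{8}{3j^2}\ \leq\ 3\ell_0 .
\]
The four terms count small levels, collisions of captain names, values $j>2\log\ell$, and collisions of team numbers. Markov's inequality gives the first claim.

Let $Y$ be the number of processes that execute line~1 before the first write to $F[m+1]$. It is dominated by the number of failures before a success of probability $2^{-m-1}$, so $\E[Y(Y-1)]\leq 8\cdot4^m$. Every recruit of level $m$ is among these processes, and the recruit coins are independent of the levels $\ell$. Two recruits of level $m$ thus share a name with probability at most $8\cdot 4^m\rho_m^2N_m^{-5}=8/N_m$. The sum over $m\geq\ell_0$ is $o(1)$.
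\end{proof}

Let $\mathcal{G}$ be the event that the conclusions of Lemmas~\ref{lem:clock}, \ref{lem:order} and~\ref{lem:exempt} all hold.

\begin{lemma}\label{lem:captain}
Outside an event of probability $o(1)$, if $\mathcal{G}$ holds then at most one captain stays in line~9 before time $T$.
\end{lemma}

\begin{proof}
Fix $\ell\geq\ell_0$. Let $P=\lceil 2^\ell/N_\ell\rceil$, and let $\phi$ be the time of the first write to $F[\ell+1]$. Let $Q(t)$ be the set of processes that execute line~3 before $\phi$ and line~5 before $t$. Let $B(t)$ be the set of processes that are $(Q(t),t,P,\ell^{18})$-neglected in Wait~1. This set depends only on $\phi$, $t$ and the schedule, and $|B(t)|<2P\ell^{18}$ by Lemma~\ref{lem:neglect}.

Call $p$ \emph{unlucky} if it has level $\ell$, belongs to $B(t_0)$, and is not the first writer of $\reg{Door}$. We first bound the number of unlucky processes. This takes some care, because $t_0$ depends on the level of $p$.

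Let $\omega$ be the vector of all levels. Define a set of times $\mathcal{T}(\omega)$ consisting of the writes to $\reg{Door}$ by captains of level $\ell-1$ or $\ell$, together with the first such write by a captain of any other level. By \eqref{eq:geo}, $\E|\mathcal{T}|\leq5$.

Suppose that $p$ is unlucky in $\omega$, and let $\omega'$ be obtained by changing its level to $1$. This leaves $\phi$ unchanged. Every other captain remains a captain, and new captains can appear only at level $\ell-1$. Hence $t_0(\omega)\in\mathcal{T}(\omega')$, and $p$ lies in the set $\bigcup_{t\in\mathcal{T}(\omega')}B(t)$, which is determined by $\omega'$. For fixed $p$ the map $\omega\mapsto\omega'$ is injective, and $\Pr[\omega]=2^{1-\ell}\Pr[\omega']$. Summing over $p$, the expected number of unlucky processes is at most
\[
2^{1-\ell}\ \E\Big|\bigcup_{t\in\mathcal{T}}B(t)\Big|\ \leq\ 2^{1-\ell}\cdot5\cdot2P\ell^{18}\ \leq\ \frac{40\,\ell^{18}}{N_\ell}\,.
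\]
The sum over $\ell\geq\ell_0$ is $o(1)$. We discard the event that some level has an unlucky process.

Now fix the captain coins. Let $p$ be a captain of level $\ell$ that posts team $v$ and is served in Wait~1 by at least $P$ processes of $Q(t_0)$. Note that $v\leq V_\ell\leq\ell$. For each server, fix a half that lies inside $p$'s wait. Independently of the others, the server draws $m=\ell$, $w=v$ and that half with probability $\rho_\ell/(2\ell)$. The number of servers that do so is binomial with mean at least $N_\ell/(2\ell)$. By Chebyshev's inequality, it is at least $N_\ell/(4\ell)$ except with probability at most $8\ell/N_\ell$. Each level has at most $2$ captains in expectation, so we may discard all of these failures at a cost of $\sum_{\ell\geq\ell_0}16\ell/N_\ell=o(1)$.

Finally, assume $\mathcal{G}$. Let $p$ be a captain of level $\ell$, other than the first writer of $\reg{Door}$, that posts team $v$ and executes line~9 before $T$. Then $p\in Q(t_0)$, it executed line~4 before $t_0$, and its Wait~1 starts after $t_0$. By Lemma~\ref{lem:clock}(b), there are not $\ell^{18}$ disjoint clock rounds between $t_0$ and the end of that wait. Since $p$ is not unlucky, it is served by at least $P$ processes of $Q(t_0)$.

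At least $N_\ell/(4\ell)$ of them draw the values above. Each of these reads $0$ in lines~2 and~5, obtains its name, and finds $p$'s post. It thus joins team $v$ and takes its action step inside $p$'s wait. By \eqref{eq:params} and Lemma~\ref{lem:order}(a), the team completes during this wait, so $p$ does not stay in line~9.
\end{proof}

\begin{lemma}\label{lem:member}
Outside an event of probability $o(1)$, if $\mathcal{G}$ holds then the following are true for every member, with name $b\in\mathcal{R}_m$ and team $w$.
\begin{enumerate}
\item[(a)] If its Wait~2 ends before $T$, then every pair $(b,c)$ with $c\in\mathcal{R}_m$ is picked by a witness search lying inside that wait.
\item[(b)] If its Wait~3 ends before $T$, then every pair $(i,w)$ with $1\leq i<w$ is picked by a lookup lying inside that wait.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $m$, write $W=N_m^5$, and let $Q$ be the set of all participants. By Lemma~\ref{lem:neglect}, fewer than $4W^{13}$ processes are $(Q,t_0,W^4,W^9)$-neglected in Wait~2 or Wait~3. This set does not depend on the recruit coins. The probability that one of its processes draws recruit level $m$ is at most $4W^{13}\rho_m=4N_m^{67}2^{-m}$. The sum over $m\geq\ell_0$ is $o(1)$, and we discard this event.

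A member has read $\reg{Door}=0$, so it executed line~4 before $t_0$. It has also read a post, so its Waits~2 and~3 start after $t_0$. If one of these waits ends before $T$, Lemma~\ref{lem:clock}(b) excludes $W^9$ disjoint clock rounds between $t_0$ and its end. Since the member is not neglected, at least $W^4$ processes serve it in that wait.

Given the captain and recruit coins, consider any member's Wait~2 or Wait~3 in which it has at least $W^4$ servers. A service round picks each required pair with probability at least $W^{-3}$, where for (b) we use $w\leq m\leq W$. A given pair is therefore missed with probability at most $e^{-W}$. There are $W$ names and at most $2W$ pairs for each. The sum of $2W^2e^{-W}$ over $m\geq\ell_0$ is $o(1)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}: counting the survivors}

Condition on which members access $\reg{Gate}$. Each access is then independently a read or a write with probability $1/2$. So with probability at least $1/4$, the first access (if there is one) is a read and the second (if there is one) is a write. This event, the event $\mathcal{G}$, and the conclusions of Lemmas~\ref{lem:captain} and~\ref{lem:member} hold together with probability at least
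\[
\frac14-\frac1{40}-\frac1{100}-o(1)\ \geq\ \frac15
\]
for $\ell_0$ large enough. Assume from now on that they all hold.

There is at most one gatekeeper. If any team completes, then by Lemmas~\ref{lem:order}(a) and~\ref{lem:structure}(a) the first team makes the first access to $\reg{Gate}$, and does so before it completes. The first team thus has a gatekeeper that acts before the team completes. We now show in three steps that no delegate stays before time $T$.

\paragraph{The reports are complete.} Suppose that a member $b$ of team $w$ becomes a delegate before $T$. It read $\reg{Fin}[w]=1$ before its Wait~2. Let $c$ be any member whose action step precedes the completion of team $w$. Both names lie in the same set $\mathcal{R}_m$, since all members have the level given in $\reg{Post}[w]$. If $c$ had not resigned by the end of $b$'s Wait~2, it would be active throughout that wait. By Lemma~\ref{lem:member}(a), a witness search inside the wait would then set $\reg{OK}[b]$, and $b$ would not become a delegate. So every such $c$ has resigned by then.

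This has two consequences. First, $w$ is not the first team, whose gatekeeper never resigns. Second, for each register $X$ that team $w$ reads in tier 1 or 2, the first reader has finished its join round before $b$ writes $\reg{Query}[w]$. A later reader of $X$ can see $0$ only if the first one did. From this point on, therefore,
\begin{equation}\label{eq:reports}
\reg{Zero}[w,X]=1\quad\Longleftrightarrow\quad\mbox{the first read of $X$ by team $w$ returned $0$.}
\end{equation}

\paragraph{The handshakes do not conflict.} By \eqref{eq:reports}, a delegate executing line~14 before $T$ takes branch~(D) if its team is leading. If its team is not leading, then $\reg{Zero}[w,\reg{Big}[w]]=0$ and $\reg{Big}[w]=1$, so it takes branch~(U). Thus, before $T$, the register $\reg{Up}[i]$ is written only if team $i$ is not leading.

A lookup reads $\reg{Query}[w]$ before it reads the reports. By \eqref{eq:reports}, every value written to $\reg{Hint}[w]$ before $T$ is a predecessor of $w$. By Lemma~\ref{lem:structure}(b), before $T$ the register $\reg{Mark}[i]$ is written only if team $i$ is leading.

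\paragraph{No delegate stays.} Consider a delegate of team $w$ that finishes line~14 before $T$. If the team is not leading, the delegate takes branch~(U) and reads $\reg{Mark}[w]=0$. Suppose that the team is leading. It is not the first team, so it has a predecessor by Lemma~\ref{lem:structure}(c). By Lemma~\ref{lem:member}(b) and \eqref{eq:reports}, a lookup inside the delegate's Wait~3 writes $\reg{Hint}[w]$. The delegate therefore reads some predecessor $i$ there. It finds $\reg{Arr}[i]=1$ and, since team $i$ is leading, it finds $\reg{Up}[i]=0$. In neither case does it stay.

\medskip

A survivor that is neither exempt nor pinned has set its stay flag and read $\reg{Done}=0$, so all of its steps precede $T$. It is therefore either the gatekeeper or the one captain allowed by Lemma~\ref{lem:captain}. With at most $300\ell_0$ exempt processes and at most one pinned process, there are at most $300\ell_0+3=C$ survivors. This proves part~(ii). \qed

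\end{document}
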